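# Threshold Identification and the Converse of the Lagrange–Dirichlet Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study equilibria of mechanical systems with smooth kinetic energy and analytic potential. We prove that such an equilibrium is Lyapunov stable if and only if it is a strict local minimum of the potential. To our knowledge, the case of a non-strict minimum was open for three or more degrees of freedom. The result holds more generally for subanalytic potentials of class $C^2$. We construct a formal escaping motion by proximal steps on series with rational exponents. A threshold based on the residual identifies a smooth stratum after finitely many steps, without a nondegeneracy condition, and this allows the residual to be driven to zero. An energy estimate then produces true motions that follow the formal one. When the equilibrium is not a local minimum, the same argument gives a motion asymptotic to it.

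## 1 Introduction

By the Lagrange–Dirichlet theorem, a mechanical system is stable at every strict local minimum of its potential. The converse is false for $C^\infty$ potentials [18]. A question going back to Lyapunov [15] is *whether, for an analytic potential, every equilibrium other than a strict local minimum is unstable*; see also [1, Problem 1971-4]. We prove that this is so in every dimension.

We consider the Lagrangian $\frac12\langle G(X)\dot X,\dot X\rangle-U(X)$ near $0\in\mathbb R^n$. Its motions $X(T)$ satisfy
$$
\mathcal A(X):=G(X)\ddot X+\Gamma(X)[\dot X,\dot X]=-\nabla U(X), \tag{1.1}
$$
where $\Gamma$ is the symmetric bilinear map formed by the Christoffel symbols of the first kind of $G$. The following hypotheses are in force throughout.

**Assumption 1.1.**

1. $G$ is a $C^\infty$ field of symmetric positive definite matrices.
2. $U$ is subanalytic and $C^2$ near $0$, with $U(0)=0$ and $\nabla U(0)=0$.

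Every analytic potential is locally subanalytic. The equilibrium $0$ is *stable* if, for every $\delta>0$, all motions with sufficiently small $|X(0)|+|\dot X(0)|$ satisfy $|X(T)|+|\dot X(T)|<\delta$ for $T\ge0$.

Two potentials show the difficulties that arise at a non-strict minimum.

**(a) A stiffening valley.** For $U=x_1^2x_2^2$, the transverse stiffness grows along each axis. A transverse oscillation can absorb the kinetic energy of an outgoing particle and turn it back. Escaping motions must therefore be aimed accurately.

**(b) A bent horn.** For $U=(x_2^2+(x_3-x_1^2)^2-x_1^5)^2$, the set of minima is a thin curved horn with its tip at $0$. It contains no straight segment issuing from $0$ along which to aim.

### 1.1 Related Work and Motivation

Most earlier work concerns equilibria that are not local minima. Lyapunov [15] treated the case in which the Hessian has a negative eigenvalue. Kozlov and Palamodov [12] and Kozlov [11] constructed asymptotic motions from series expansions, under conditions on the lowest-order terms of $U$. Instability at an arbitrary non-minimum of an analytic potential is due to Palamodov [19]; see also the later treatment by Burgos [3]. These arguments use motions of negative or zero energy. At a minimum of $U$, the only such motions nearby are equilibria.

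For non-strict minima, Laloy and Peiffer [14] proved instability for analytic systems with two degrees of freedom. Burgos, Maderna and Paternain [4] treated a class of potentials that are minimized on a hypersurface. Burgos and Paternain [5] proved that, in dimension three, the unstable points contain an open dense subset of the non-strict minima. We know of no result that covers every non-strict minimum in some dimension $n\ge3$.

Our construction resembles an idea from sparse optimization. Xia, Tao and Yin [24] combine proximal steps with a threshold that decays more slowly than the error of the iterates. The threshold finds the smooth stratum containing the limit after finitely many steps, even when the multiplier lies on the relative boundary of the subdifferential. A Newton-type step can then be taken on that stratum. Identification rules of this kind go back to Facchinei, Fischer and Kanzow [9]. Here the iterates are arcs, the multiplier is a reaction force, and the residual is the error in Newton's equation.

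We borrow several ideas. The use of formal motions follows Kozlov [11], and our chains of series are pseudo-convergent in the sense of valuation theory [10]. Moussu [17] constructed invariant curves of analytic gradient fields, a first-order analogue of our problem. The passage from stiff potentials to constrained motion originates with Rubin and Ungar [23]. Vector fields $V$ with $\langle V,\nabla U\rangle=O(U)$ appear in [5, 19], and Lipschitz fields tangent to singular sets are due to Mostowski [16].

### 1.2 Main results

Under Assumption 1.1 we prove the following.

1. Every non-strict local minimum is unstable (Theorem 6.3(i)). This is the main contribution. There is no condition on the dimension, on the singularities of the set of minima, or on the order of vanishing of $U$.
2. If $0$ is not a local minimum, a nonconstant motion tends to the equilibrium as $T\to-\infty$, with a limiting direction (Theorem 6.3(ii)). For analytic potentials, the resulting instability is Palamodov's theorem. Our proof does not use that theorem.
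3. Consequently, **the equilibrium is stable if and only if it is a strict local minimum of $U$** (Corollary 6.4).

**Organization.** Section 2 collects tools from subanalytic geometry. Section 3 defines the proximal step. Section 4 proves finite identification and obtains a formal motion. Section 5 constructs vector fields along this motion, and Section 6 proves instability. Section 7 concludes. Appendix A contains the proof of a selection theorem.

## 2 Preliminaries

Norms are Euclidean, and "subanalytic" means globally subanalytic. We use cell decomposition, definable choice and dimension theory as in [7]. In particular, the frontier $\operatorname{fr}M=\overline M\setminus M$ of a nonempty set has smaller dimension than $M$.

Let $\mathbb F$ be the field of real formal series $\sum_{\beta\in\mathbb Q}c_\beta t^\beta$ that have only finitely many terms below each given exponent. It is ordered so that $t$ is positive and smaller than every positive real number. The least exponent of a series, or of a vector of series, is denoted by $\operatorname{ord}a$, with $\operatorname{ord}0=\infty$. In $\mathbb F$, the notation $a=O(t^\rho)$ means $\operatorname{ord}a\ge\rho$. The field is complete in the $t$-adic topology, which is also its order topology. The derivation $\partial=t\,d/dt$ satisfies
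$$
\operatorname{ord}\partial a\ge\operatorname{ord}a. \tag{2.1}
$$
Let $\mathbb P\subset\mathbb F$ be the dense subfield of convergent Puiseux series. Its elements are the germs at $0^+$ of subanalytic functions of one variable.

**Proposition 2.1 (Transfer [6]).** *With their restricted analytic functions, $\mathbb R\subset\mathbb P\subset\mathbb F$ are elementary extensions. A first-order formula holds for elements of $\mathbb P$ if and only if it holds for their values at all small real $t>0$.*

Thus every subanalytic set $Y$ has an extension $Y(\mathbb F)$ with the same first-order properties. A set or map over $\mathbb F$ is called *definable* if it is a member of a subanalytic family with parameters in $\mathbb F$.

**Lemma 2.2.**

(i) *If $Y\subset\mathbb F^d$ is definable with parameters in $\mathbb P$, then $Y\cap\mathbb P^d$ is dense in $Y$.*

(ii) *Let $h$ be a subanalytic $C^1$ map on a subanalytic $C^1$ manifold $M$. For $a\in M(\mathbb F)$, we have $\partial a\in T_aM$ and $\partial(h(a))=Dh(a)\partial a$.*

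(iii) *A definable, upward closed subset of $(0,\infty)\subset\mathbb F$ that contains all infinitely large elements contains a real number.*

(iv) *If $h:[0,\infty)\to\mathbb F$ is definable, then $\operatorname{ord}h(\lambda)$ takes finitely many values as $\lambda$ ranges over the nonnegative real numbers.*

*Proof.* (i) Let $a\in Y$ and let $a'$ be a truncation with $|a-a'|<t^N$. The statement that some $b\in Y$ satisfies $|b-a'|<t^N$ transfers to $\mathbb P$.

(ii) This is the chain rule when $a\in M(\mathbb P)$. It extends by (i), since $\partial$, $h$, $Dh$ and the tangent projection are continuous.

(iii) The set has an infimum in $\mathbb F$. If the infimum were infinitely large, half of it would belong to the set.

(iv) By the preparation theorem [8] and transfer, outside finitely many points $h$ is piecewise of the form $c|\lambda-\theta|^r u(\lambda)$. There are finitely many pieces, with $c,\theta\in\mathbb F$, $r\in\mathbb Q$ and $\frac12\le u\le2$. For real $\lambda$, the order of $\lambda-\theta$ takes at most two values. ∎

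We need three further known results. The first is the $\Lambda_2$-regular decomposition [13]. Its constants are uniform in subanalytic families [21], so it transfers to $\mathbb F$ with a real constant.

**Proposition 2.3.** *Every bounded definable set is a finite union of points and cells $M=\Phi(\Omega)$. Here $\Omega\subset\mathbb F^j$ is open and bounded, $\Phi(u)=(u,\varphi(u))$ in suitable orthonormal coordinates, $\varphi$ is definable and $C^2$, and for a real constant $C$,*
$$
\|D\Phi(u)\|\le C,\qquad \|D^2\Phi(u)\|\le C/\operatorname{dist}(u,\operatorname{fr}\Omega).
$$

**Proposition 2.4 (Puiseux's theorem with parameters [22]).** *Let $h(p,s)$ be a bounded subanalytic map on $O\times(0,1)$, where $O\subset\mathbb R^j$ is nonempty and open. There are a nonempty open set $O'\subset O$ and an integer $q\ge1$ such that $h(p,s^q)$ extends analytically to a neighborhood of $O'\times\{0\}$.*

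**Proposition 2.5 (Lipschitz selection).** *Let $d$ be a subanalytic pseudometric on a subanalytic set $Y$, and let $(F(x))_{x\in Y}$ be a subanalytic family of nonempty affine subspaces of $\mathbb R^r$. Suppose that $F$ has an $\ell$-Lipschitz selection on every subset of at most $2^{r+1}$ points. Then $F$ has a subanalytic $C(r)\ell$-Lipschitz selection on $Y$.*

This is Shvartsman's finiteness principle (see [2]) together with its definable version by Parusiński and Rainer [20]. Appendix A recalls the argument.

## 3 The Proximal Step on Arcs

From now on, $0$ is not a strict local minimum. After a linear change of coordinates, $G(0)=I$. The function $m(t)=\min_{|x|=t}U(x)$ is subanalytic and is nonpositive for arbitrarily small $t$.

Choose $\delta_0>0$ so small that Assumption 1.1 and $G\succeq I/2$ hold near $B=\{|x|\le3\delta_0\}$, and that one of the following cases holds on $(0,3\delta_0]$.

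- **Case I (non-strict minimum).** Here $m\equiv0$, and we put $\kappa=0$.
- **Case II (no minimum).** Here $m$ is negative and strictly decreasing, and $m(t)=-c_0t^{2\kappa}(1+o(1))$ with $c_0>0$. We have $\kappa\ge1$ because $U=O(|x|^2)$.

Let $Z_t=\{x\in B:U(x)\le m(t)\}$. For $\lambda\ge0$, define the set of proximal normals
$$
\Sigma_\lambda(t)=\Big\{(z,\nu):z\in Z_t,\ |\nu|\le1,\ \langle\nu,x-z\rangle\le\tfrac\lambda2|x-z|^2\ \text{ for all }x\in Z_t\Big\}. \tag{3.1}
$$
Let $\Sigma_\lambda\subset\mathbb F^{2n}$ be given by the same formula, with $t$ the indeterminate. It is closed, bounded and definable.

Choose $\gamma^0\in\mathbb P^n$ with $|\gamma^0|=t$ and $U(\gamma^0)=m(t)$. Then $\gamma^0=te+o(t)$ for a real unit vector $e$. We have
$$
a^0:=(\gamma^0,-\kappa\gamma^0)\in\Sigma_\kappa .
$$
This is immediate in Case I. In Case II it follows from $|x|\ge|\gamma^0|$ on $Z_t$.

For $a=(\gamma,\nu)$ with $\operatorname{ord}(a-a^0)>1$, evaluate $G(\gamma)$ and $\Gamma(\gamma)$ by their Taylor series at $0$. The formal version of $t^2\mathcal A(\gamma)$ is
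$$
\mathcal B(\gamma)=G(\gamma)(\partial^2-\partial)\gamma+\Gamma(\gamma)[\partial\gamma,\partial\gamma].
$$
Define the *residual*
$$
\mathcal R(a)=S(a)\mathcal B(\gamma)+\kappa G(\gamma)\partial\gamma+\nu, \tag{3.2}
$$
where
$$
S(a)=1\ \text{ in Case I},\qquad
S(a)=-\frac{2m}{\partial m}\,\frac{\langle\nu,\partial\gamma\rangle}{\langle G(\gamma)\partial\gamma,\partial\gamma\rangle}\ \text{ in Case II}.
$$
In Case I, the equation $\mathcal R=0$ describes motion in the set of minima with reaction force $-\nu/t^2$. In Case II, it describes a reparametrized motion of zero energy; see Lemma 6.1.

In both cases $S(a^0)$ has leading term $1$. Fix $\vartheta\in(0,1]$ with $\gamma^0=te+O(t^{1+\vartheta})$ and $S(a^0)=1+O(t^\vartheta)$. Put
$$
\mathcal D=\{a:a-a^0=O(t^{1+\vartheta})\},\qquad
\chi(s)=s(s-1+\kappa),\qquad
\mathcal L(\xi,\zeta)=\chi(\partial)\xi+\zeta .
$$
The function $\chi$ is strictly increasing on $[1,\infty)$. We set $\chi(\infty)=\infty$.

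**Lemma 3.1.** *Let $a\in\mathcal D$ and $\Delta=O(t^\rho)$ with $\rho\ge1+\vartheta$. Then $\mathcal R(a)=O(t^{1+\vartheta})$ and*
$$
\mathcal R(a+\Delta)=\mathcal R(a)+\mathcal L\Delta+O(t^{\rho+\vartheta}). \tag{3.3}
$$

*Proof.* We have $(\partial^2-\partial)te=0$ and $G(\gamma)=I+O(t)$. Hence $\mathcal B(\gamma)$ and $\kappa G(\gamma)\partial\gamma+\nu$ are both $O(t^{1+\vartheta})$.

Write $\Delta=(\xi,\zeta)$. The increments of $\mathcal B(\gamma)$ and $G(\gamma)\partial\gamma$ are $(\partial^2-\partial)\xi+O(t^{\rho+1})$ and $\partial\xi+O(t^{\rho+1})$, respectively. In Case II, the two inner products in $S$ have order $2$ and change by $O(t^{\rho+1})$. So $S$ changes by $O(t^{\rho-1})$, and $S=1+O(t^\vartheta)$ on $\mathcal D$. Substitution in (3.2) proves both claims. ∎

**Definition 3.2.** Write $\rho(a)=\operatorname{ord}\mathcal R(a)$. A point $a\in\mathcal D$ is *admissible* if $a\in\Sigma_\lambda$ for some real $\lambda<\chi(\rho(a))$. An admissible point $b$ *refines* an admissible point $a$ if $b-a=O(t^{\rho(a)})$.

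The point $a^0$ is admissible because $\kappa=\chi(1)$. If $b$ refines $a$, then $\rho(b)\ge\rho(a)$ by (3.3). Refinement is therefore transitive.

Given an admissible $a=(\gamma,\nu)$ with $\rho=\rho(a)<\infty$, the proximal step is
$$
\mu=\chi(\rho),\qquad
v=\gamma+\frac{\nu-\mathcal R(a)}{\mu},\qquad
\gamma^+\in\operatorname*{argmin}_{x\in Z_t}|x-v|,\qquad
\nu^+=\mu(v-\gamma^+). \tag{3.4}
$$
The minimum is taken over $\mathbb F$ and is attained by transfer.

**Theorem 3.3.** *The point $a^+=(\gamma^+,\nu^+)$ refines $a$, and $\rho(a^+)>\rho(a)$.*

*Proof.* Let $a\in\Sigma_\lambda$ with $\lambda<\mu$, and put $\xi=\gamma^+-\gamma$. The inequality $|\gamma^+-v|\le|\gamma-v|$ and (3.1) give
$$
\tfrac\mu2|\xi|^2\le\langle\nu-\mathcal R(a),\xi\rangle\le\tfrac\lambda2|\xi|^2+|\mathcal R(a)|\,|\xi|.
$$
Since $\mu-\lambda$ is a positive real number, $\xi=O(t^\rho)$. Also $\nu^+-\nu=-\mathcal R(a)-\mu\xi=O(t^\rho)$. By (3.3),
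$$
\mathcal R(a^+)=(\chi(\partial)-\chi(\rho))\xi+O(t^{\rho+\vartheta}).
$$
The operator on the right annihilates $t^\rho$, so $\rho(a^+)>\rho$. Finally, expanding $|x-v|^2\ge|\gamma^+-v|^2$ for $x\in Z_t$ gives $a^+\in\Sigma_\mu$, and $\mu<\chi(\rho(a^+))$. ∎

## 4 Finite Identification via Thresholding

Each proximal step can introduce new denominators, so the orders of the residuals might accumulate at a finite value. Identification allows us to pass such a value.

Let $(a^k)$ be a sequence in which $a^{k+1}$ refines $a^k$ and the finite numbers $\rho_k=\rho(a^k)$ increase strictly to $\rho_\infty\le\infty$. Then
$$
a^l-a^k=O(t^{\rho_k})\qquad(l\ge k). \tag{4.1}
$$
This bound of the error by the residual has the role played by the KL error bound in [24].

We *discard* a nonempty definable set $Y$ at step $k$ if $\operatorname{ord}\operatorname{dist}(a^k,Y)<\rho_k$. Equivalently,
$$
\operatorname{dist}(a^k,Y)\ge|\mathcal R(a^k)|^{\alpha}\quad\text{for some rational }\alpha\in(0,1).
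$$
A set that is never discarded is called *active*.

**Lemma 4.1.** *Suppose that $\rho_\infty<\infty$. There is an active set $M\subset\Sigma_{\chi(\rho_\infty)}$ that is either a point or a cell as in Proposition 2.3. If $M$ is a cell, then $\operatorname{ord}\operatorname{dist}(a^k,\operatorname{fr}M)$ equals a constant $\tau<\rho_k$ for all large $k$.*

*Proof.* The distance to a set is $1$-Lipschitz. By (4.1), if $Y$ is discarded at step $k$, then $\operatorname{ord}\operatorname{dist}(a^l,Y)$ is the same for all $l\ge k$. Hence $Y$ stays discarded, and an active finite union has an active member.

The set $\Sigma_{\chi(\rho_\infty)}$ contains every $a^k$, so it is active. Take an active definable subset of least dimension, decompose it by Proposition 2.3, and let $M$ be an active piece. The frontier of a cell $M$ is nonempty, lies in $\Sigma_{\chi(\rho_\infty)}$, and has smaller dimension. It is therefore discarded after finitely many steps. ∎

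**Theorem 4.2.** *There is an admissible point that refines every $a^k$.*

*Proof.* We first find $b\in\mathbb F^{2n}$ with
$$
b-a^k=O(t^{\rho_k})\quad\text{for all }k. \tag{4.2}
$$
If $\rho_\infty=\infty$, take the limit of the sequence. Otherwise apply Lemma 4.1. If $M$ is a point, that point satisfies (4.2). So let $M=\Phi(\Omega)$ be a cell.

*Step 1: linearization on $M$.* Choose $b^k=\Phi(u^k)$ with $b^k-a^k=O(t^{\rho_k})$. Then $\mathcal R(b^k)=O(t^{\rho_k})$, and $u^l-u^k=O(t^{\rho_k})$ for $l\ge k$.

Following a shortest segment from $u^k$ to $\operatorname{fr}\Omega$ gives
$$
\operatorname{dist}(b^k,\operatorname{fr}M)\le C\operatorname{dist}(u^k,\operatorname{fr}\Omega).
$$
Thus $\operatorname{ord}\operatorname{dist}(u^k,\operatorname{fr}\Omega)\le\tau$ for large $k$. Fix such an index $k_0$ with
$$
2\rho_{k_0}-\tau>\rho_\infty,\qquad \rho_{k_0}+\vartheta>\rho_\infty .
$$
Put $A=D\Phi(u^{k_0})$ and $h^k=u^k-u^{k_0}$. Taylor's formula, Proposition 2.3 and (3.3) give, for $k\ge k_0$,
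$$
b^k=b^{k_0}+Ah^k+O(t^{\rho_\infty}),\qquad
\mathcal R(b^{k_0})+\mathcal L(Ah^k)=O(t^{\rho_k}). \tag{4.3}
$$

We have $A=O(1)$. Its constant term $A_0$ is injective, because $\Phi$ parametrizes a graph.

Along any $C^1$ curve $(z(s),\nu(s))$ in $M$, inequality (3.1) for both signs of $s$ gives $\langle\nu(0),z'(0)\rangle=0$. Hence the form $\sum\nu_i\,dz_i$ vanishes on $M$, and so does its differential. Taking constant terms yields
$$
\langle\xi,\zeta'\rangle=\langle\xi',\zeta\rangle\quad\text{for all }(\xi,\zeta),(\xi',\zeta')\in\operatorname{range}A_0. \tag{4.4}
$$

*Step 2: finitely many exponents.* The coefficients of $h^l$ below $\rho_k$ are the same for all $l\ge k$. They define a formal sum $h=\sum_{\beta<\rho_\infty}h_\beta t^\beta$. Its exponents exceed $1$, and only finitely many lie below each $\rho_k$. We show that the sum is finite.

Choose an integer $q\ge1$ such that all exponents below $\rho_\infty$ in $A$ and $\mathcal R(b^{k_0})$ belong to $q^{-1}\mathbb Z$. Consider a nonzero class modulo $q^{-1}\mathbb Z$ that contains exponents of $h$, and let $\beta$ be the least of them. The coefficient of $t^\beta$ in the second equation of (4.3), for large $k$, shows that
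$$
A_0h_\beta=(\xi_\beta,-\chi(\beta)\xi_\beta)\quad\text{with }\xi_\beta\ne0 .
$$
For two different classes, (4.4) gives $(\chi(\beta)-\chi(\beta'))\langle\xi_\beta,\xi_{\beta'}\rangle=0$. So the vectors $\xi_\beta$ are pairwise orthogonal, and there are at most $n$ such classes.

Each class, including the zero class, has finitely many elements in $[1,\rho_\infty]$. Hence $h$ is a finite sum. By (4.3) and (4.1), the point $b=b^{k_0}+Ah$ satisfies (4.2).

*Step 3: admissibility.* This step applies in all cases. Let $a^k\in\Sigma_{\lambda_k}$ with real $\lambda_k<\chi(\rho_k)$. By (4.2),
$$
\operatorname{ord}\operatorname{dist}(b,\Sigma_{\lambda_k})\ge\rho_k .
$$
The left side takes finitely many values by Lemma 2.2(iv). It is therefore at least $\rho_\infty$ for some index $l$.

Let $a^\infty$ be a point of $\Sigma_{\lambda_l}$ nearest to $b$. Then $a^\infty$ also satisfies (4.2), so $\rho(a^\infty)\ge\rho_\infty$ by (3.3). Since $\lambda_l<\chi(\rho_\infty)$, the point $a^\infty$ is admissible. ∎

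**Theorem 4.3 (Formal motion).** *There are a real $\lambda\ge0$ and a point $a_*\in\mathcal D\cap\Sigma_\lambda$ with $\mathcal R(a_*)=0$.*

*Proof.* Suppose that every admissible point has a nonzero residual. Start from $a^0$. Given $a^k$, let $s_k$ be the supremum of $\rho$ over its refinements. By Theorem 3.3 we can choose a refinement $a^{k+1}$ with
$$
\rho_{k+1}>\rho_k,\qquad \rho_{k+1}\ge\min\{k,\ s_k-1/(k+1)\}.
$$
Theorem 4.2, followed by one proximal step, gives a common refinement $b$ with $\rho_\infty<\rho(b)<\infty$. Then $s_k\ge\rho(b)$ for every $k$. The choice of $a^{k+1}$ now forces $\rho_\infty\ge\rho(b)$, a contradiction. ∎

### 4.1 A Degenerate Example

Let $G=I$, and let $U\ge0$ be any potential on $\mathbb R^4$ with zero set
$$
Z=\{x_2=x_1^2,\ x_3^3=x_4^2\}.
$$
Let $\gamma$ parametrize the parabola $Z\cap\{x_3=x_4=0\}$ by arc length, and let $\nu=-t^2\gamma''$. This pair has zero residual.

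The regular normal cone of $Z$ at $\gamma(t)$ is the product of the normal line of the parabola and the half-plane $\{\nu_3\le0\}$. Since $\nu_3=\nu_4=0$, the multiplier lies on the relative boundary of this cone at all times. The reaction force thus does nothing to hold the particle on the cuspidal edge. The estimates below allow this degeneracy.

## 5 Lipschitz Fields along the Formal Motion

For $a=(z,\nu)$ with $|z|<\delta_0$ and $|\nu|<1$, and for $|y|<\delta_0$, define
$$
g_1=U(z+y),\qquad g_2=\langle\nu,y\rangle,\qquad g_3=U(z+y)-U(z)-\langle\nabla U(z),y\rangle .
$$
These are subanalytic $C^1$ functions of $(a,y)$ with bounded derivatives.

The series $a_*$ may diverge, so we approximate it by real arcs. It is essential that the constant in the next statement does not depend on the order of approximation.

**Theorem 5.1.** *There is a real constant $C$ with the following property. For every sufficiently large integer $N$, there are $a,\hat a\in\mathbb P^{2n}$ with*
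$$
a\in\Sigma_\lambda,\qquad a-a_*=O(t^N),\qquad \hat a-\partial a=O(t^N),
$$
*and a map $R(t,y)\in\mathbb R^n$, defined for small real $t>0$ and $|y|<\delta_0$, such that*
$$
R(t,0)=0,\qquad |R(t,y)-R(t,y')|\le C|y-y'|, \tag{5.1}
$$
$$
|D_ag_i(a,y)\hat a+D_yg_i(a,y)R(t,y)|\le C|g_i(a,y)|\qquad(i=1,2,3), \tag{5.2}
$$
$$
|R(t,y)-R(t',y)|\le C|y|\,|\log(t/t')|. \tag{5.3}
$$

*Proof.* *Step 1: a subanalytic selection.* Treat $p=(a,\hat a)$ as a parameter, and put $p_*=(a_*,\partial a_*)$. For $W=(y,u)\in\mathbb R^n\times\mathbb R^3$, let $F_p(W)$ be the set of $(R,\alpha)\in\mathbb R^n\times\mathbb R^3$ that satisfy the following affine conditions:

- $R=0$ if $y=0$;
- $\alpha_i=0$ if $u_i=0$;
- $\alpha_i=D_ag_i(a,y)\hat a+D_yg_i(a,y)R$ if $|y|<\delta_0$ and $u_i=g_i(a,y)$.

By Lemma 2.2(ii), $\partial W\in F_{p_*}(W)$ for every $W\in\mathbb F^{n+3}$. By (2.1), this selection is $\ell$-Lipschitz for every infinitely large $\ell\in\mathbb F$.

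Consider the first-order statement that $F_p$ has an $\ell$-Lipschitz selection on every set of at most $2^{n+4}+1$ points. By Lemma 2.2(iii), it holds at $p_*$ for some real $\ell$. Let $P$ be the subanalytic set of real parameters for which it holds with this $\ell$. Then $p_*\in P(\mathbb F)$.

On $P\times\mathbb R^{n+3}$, define the distance between $(p,W)$ and $(p',W')$ to be $|W-W'|$ if $p=p'$, and $|W|+|W'|$ otherwise. This is a subanalytic pseudometric. Given at most $2^{n+4}$ points, add the origin to each fiber involved and select on each fiber separately. Since $F_p(0)=\{0\}$, the combined selection is $\ell$-Lipschitz. Proposition 2.5 therefore gives a subanalytic Lipschitz selection on the whole space.

Let $R(p,y)$ be its first component at $W=(y,g_1,g_2,g_3)$. Then $R(p,0)=0$, and $R(p,\cdot)$ is Lipschitz uniformly in $p$. Replacing the coordinate $g_i$ of $W$ by zero moves $W$ by $|g_i|$ and makes $\alpha_i$ vanish. Hence $|\alpha_i|\le C|g_i|$ at $W$. So (5.1) and (5.2) hold for every $p\in P$.

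*Step 2: dependence on the parameter.* Let $M\subset P$ be a subanalytic set of least dimension with $p_*\in M(\mathbb F)$. By cell decomposition, we may take $M$ to be an analytic manifold. Removing a relatively closed subanalytic subset of smaller dimension preserves these properties.

The map $R$ is $C^1$ on a dense open subanalytic set $\Omega\subset M\times\{|y|<\delta_0\}$. After such a removal, every fiber $\Omega_p$ is dense in the ball. For $q\in T_pM$, put
$$
c(p,q)=\sup_{y\in\Omega_p\setminus\{0\}}\frac{|D_pR(p,y)q|}{|y|},\qquad K(p)=\sup_{|q|\le1}c(p,q).
$$
For $(p_*,y)\in\Omega(\mathbb F)$, the chain rule gives
$$
D_pR(p_*,y)\,\partial p_*=\partial\big(R(p_*,y)\big)-D_yR(p_*,y)\,\partial y .
$$
By (2.1) and the Lipschitz bound, the right side has order at least $\operatorname{ord}y$. Lemma 2.2(iii) now gives $c(p_*,\partial p_*)\le C_1$ for a real $C_1$.

We claim that $K$ is finite outside a subset of smaller dimension. Otherwise $K=\infty$ on an open subset of $M$. There, definable choice gives $y(p,s)\in\Omega_p\setminus\{0\}$, for $0<s<1$, with
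$$
\|D_pR(p,y(p,s))\|\ge|y(p,s)|/s .
$$
By Proposition 2.4 and $|R|\le C|y|$, on a smaller open set we can write
$$
y(p,s)=s^\beta Y(p,s^{1/j}),\qquad R(p,y(p,s))=s^\beta Q(p,s^{1/j}),
$$
with $Y,Q$ analytic and $Y(p,0)\ne0$. Differentiating in $p$ gives
$$
D_pR=s^\beta(D_pQ-D_yR\,D_pY).
$$
At a fixed $p$, this is $O(|y(p,s)|)$ as $s\to0$, a contradiction. The claim follows, and hence $K(p_*)\le t^{-N_0}$ for some integer $N_0$.

*Step 3: approximation.* Let $N>\max\{N_0,2\}$. By Lemma 2.2(i), there is a convergent pair $(p,q)=(p_*,\partial p_*)+O(t^N)$, with $p=(a,\hat a)$, such that
$$
p\in M,\quad a\in\Sigma_\lambda,\quad q\in T_pM,\quad c(p,q)\le C_1,\quad K(p)\le t^{-N_0}.
$$
Both $\hat a-\partial a$ and $q-\partial p$ are $O(t^N)$. Since $\partial p\in T_pM$,
$$
c(p,\partial p)\le c(p,q)+K(p)|\partial p-q|\le C_1+1. \tag{5.4}
$$

Set $R(t,y)=R(p(t),y)$. It remains to prove (5.3). At each small $t$, the map $R(\cdot,y)$ is continuous for $y$ in the dense set $\Omega_{p(t)}$. By (5.1), it is continuous there for every $y$.

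The set $\{(t,y):(p(t),y)\notin\Omega\}$ has dimension at most $n$. So for $y$ in a dense set, only finitely many $t$ are exceptional. For such $y$, integration of (5.4) gives (5.3). The remaining $y$ follow by (5.1). ∎

## 6 Instability Analysis

Let $a=(z,\nu)$, $\hat a=(\hat z,\hat\nu)$ and $R$ be given by Theorem 5.1. We now regard them as real functions on $(0,2\delta]$, and primes denote derivatives in $t$.

Constants $C$ and $O(\cdot)$ are independent of $N$, while $O_N(\cdot)$ and the small number $\delta$ may depend on $N$. None of them depends on the parameters $t_0$ and $\varepsilon$ introduced below. Since $a\in\mathcal D$,
$$
z=te+o(t),\quad z'=e+o(1),\quad tz''=o(1),\quad \nu=-\kappa te+o(t),\quad \nu'=-\kappa e+o(1). \tag{6.1}
$$

Let $S(t)=1+o(1)$ be given by the formula of Section 3, now with the true matrix $G(z(t))$. Put $f=\nu/(St^2)$ and
$$
\sigma=\varepsilon\ \text{ in Case I},\qquad
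\sigma=\Big(\frac{-2m}{\langle G(z)z',z'\rangle}\Big)^{1/2}\ \text{ in Case II},
$$
where $\varepsilon>0$ is a constant. In Case II, $\sigma=\sqrt{2c_0}\,t^\kappa(1+o(1))$.

Under the time change $dT=dt/\sigma$, motions of (1.1) correspond to solutions of
$$
\mathcal A(x)+\frac{\sigma'}{\sigma}G(x)x'=-\sigma^{-2}\nabla U(x). \tag{6.2}
$$
The physical velocity is $\sigma x'$.

**Lemma 6.1.** *We have $|\sigma'/\sigma|\le C/t$ and*
$$
\mathcal A(z)+\frac{\sigma'}{\sigma}G(z)z'=-f+O_N(t^{N-2}). \tag{6.3}
$$
*In Case II, also $U(z)=m$ and $f=\sigma^{-2}\nabla U(z)$.*

*Proof.* By Theorem 4.3 and (3.3), $\mathcal R(a)$ has order at least $N$. It is the asymptotic expansion of the corresponding real expression. Hence
$$
\mathcal A(z)+\frac{\kappa}{St}G(z)z'+f=O_N(t^{N-2}). \tag{6.4}
$$
This proves the lemma in Case I.

In Case II we have $\nu\ne0$, so $z$ is not an interior point of $Z_t$. Thus $U(z)=m$ and $\langle\nabla U(z),z'\rangle=m'\ne0$. By (3.1) and the Lagrange multiplier rule, $\nu$ is parallel to $\nabla U(z)$. The definitions of $S$ and $\sigma$ give $\langle f,z'\rangle=m'/\sigma^2$. Therefore $f=\sigma^{-2}\nabla U(z)$.

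Let $J=\langle G(z)z',z'\rangle$. Pairing (6.4) with $z'$, and differentiating $\sigma^2J=-2m$, we obtain
$$
\tfrac12J'+\frac{\kappa}{St}J+\frac{m'}{\sigma^2}=O_N(t^{N-2}),\qquad
\tfrac12J'+\frac{\sigma'}{\sigma}J+\frac{m'}{\sigma^2}=0 .
$$
Hence $\sigma'/\sigma=\kappa/(St)+O_N(t^{N-2})$, which proves the remaining claims. ∎

**Lemma 6.2.** *There is $\Lambda\ge10$, independent of $N$, such that the following hold for $t\le\delta$ and $|y|\le t/\Lambda$.*

(i) *In Case I, if $U(z+y)\le\varepsilon^2$, then $g_2\le\Lambda|y|^2+\eta(\varepsilon)$, where $\eta(\varepsilon)\ge0$ tends to zero with $\varepsilon$.*

(ii) *In Case II, $\sigma^{-2}g_3\ge-\Lambda|y|^2/t^2$.*

*Proof.* Put $x=z+y$.

(i) Let $\omega$ be the largest distance from a point of $B\cap\{U\le\varepsilon^2\}$ to the zero set of $U$ in $B$. By compactness, $\omega\to0$ as $\varepsilon\to0$. Applying (3.1) at a zero nearest to $x$ gives
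$$
g_2\le\tfrac\lambda2(|y|+\omega)^2+\omega\le\lambda|y|^2+\lambda\omega^2+\omega .
$$

(ii) Assume $y\ne0$. For a constant $\Lambda_0\le\Lambda$, put
$$
s=\frac{\langle\nu,y\rangle}{\langle\nu,z'\rangle}+\Lambda_0\frac{|y|^2}{t}.
$$
By (6.1), $\langle\nu,z'\rangle\le-\kappa t/2$ and $|s|\le5|y|\le t/2$. Moreover, $|x-z(t+s)|\le C|y|$ and
$$
\langle\nu(t+s),x-z(t+s)\rangle=\langle\nu,y-sz'\rangle+O(|y|^2)\ge(\kappa\Lambda_0/2-C)|y|^2,
$$
with $C$ independent of $\Lambda_0$. Fix $\Lambda_0$ so large that $x$ violates the inequality in (3.1) at time $t+s$. Then $x\notin Z_{t+s}$, so
$$
U(x)>m(t+s)=m+m's+O(t^{2\kappa-2}|y|^2).
$$
Lemma 6.1 gives $m'\langle\nu,y\rangle/\langle\nu,z'\rangle=\langle\nabla U(z),y\rangle$. Hence $g_3\ge-Ct^{2\kappa-2}|y|^2$. The claim follows for large $\Lambda$. ∎

**Theorem 6.3.** *Suppose that Assumption 1.1 holds.*

(i) *Let $0$ be a non-strict local minimum. There is $\delta>0$ such that every neighborhood of $0$ contains a point $x_0$ with the following property. For some $v_0$ with $|v_0|\le2$ and all sufficiently small $\varepsilon>0$, the motion with initial data $(x_0,\varepsilon v_0)$ reaches $\{|X|\ge\delta/2\}$ by time $\delta/\varepsilon$.*

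(ii) *If $0$ is not a local minimum, there is a nonconstant motion with $(X,\dot X)\to(0,0)$ as $T\to-\infty$, along which $X/|X|$ converges.*

*Proof.* Fix $t_0\in(0,\delta)$, and solve (6.2) with $x(t_0)=z(t_0)$ and $x'(t_0)=\hat z(t_0)/t_0$. Put
$$
y=x-z,\qquad V=\frac{\hat z+R(t,y)}{t},\qquad w=x'-V .
$$
Then $y(t_0)=w(t_0)=0$. We work on the maximal subinterval of $[t_0,\delta]$ starting at $t_0$ on which
$$
|y|\le t/\Lambda,\qquad |w|\le1. \tag{6.5}
$$
All functions below are locally Lipschitz in $t$, and their derivatives are taken almost everywhere.

*Step 1: the relative energy.* Define
$$
\psi=\varepsilon^{-2}g_1-t^{-2}g_2,\quad \iota=\eta(\varepsilon)/t_0^2\quad\text{in Case I},\qquad
\psi=\sigma^{-2}g_3,\quad \iota=0\quad\text{in Case II},
$$
and
$$
E=\tfrac12\langle G(x)w,w\rangle+\psi+(\Lambda+1)\frac{|y|^2}{t^2}+2\iota .
$$
In Case I, conservation of energy gives $0\le U(x)\le\varepsilon^2$. Thus Lemma 6.2 applies in both cases and yields
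$$
E\ge\tfrac14|w|^2+|y|^2/t^2. \tag{6.6}
$$
It also yields
$$
\varepsilon^{-2}g_1+t^{-2}|g_2|\le CE\ \text{ in Case I},\qquad
\sigma^{-2}|g_3|\le CE\ \text{ in Case II}. \tag{6.7}
$$
For example, in Case I the energy $E$ is the sum of five nonnegative terms: the kinetic term, $\varepsilon^{-2}g_1$, $(\Lambda|y|^2-g_2)/t^2+\iota$, $|y|^2/t^2$ and $\iota$.

*Step 2: the kinetic term.* Since $\hat z-tz'$ is a Puiseux series of order at least $N$,
$$
y'=w+R(t,y)/t+O_N(t^{N-1}). \tag{6.8}
$$
Together with (5.1), (5.3) and (6.6), this gives
$$
|x'-z'|+|V-z'|+t|V'-z''|\le C\sqrt E+O_N(t^{N-1}).
$$
By (6.1) and (6.3), it follows that
$$
G(x)V'+\Gamma(x)[x',V]+\frac{\sigma'}{\sigma}G(x)x'=-f+O(\sqrt E/t)+O_N(t^{N-2}).
$$
The Christoffel symbols satisfy
$$
\big(\tfrac12\langle G(x)w,w\rangle\big)'=\langle w,G(x)w'+\Gamma(x)[x',w]\rangle .
$$
Substituting $w=x'-V$ and using (6.2), we obtain
$$
\big(\tfrac12\langle G(x)w,w\rangle\big)'=-\langle\sigma^{-2}\nabla U(x)-f,w\rangle+O(E/t)+O_N(t^{N-2}). \tag{6.9}
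$$

*Step 3: the potential term.* By (5.2) and (6.8), along the solution,
$$
|g_i'-D_yg_i\,w|\le C|g_i|/t+O_N(t^{N-1})\qquad(i=2,3).
$$
For $g_1=U(x)$ there is no approximation error. Indeed, (5.2) gives
$$
|g_1'-\langle\nabla U(x),w\rangle|=|\langle\nabla U(x),V\rangle|\le C|g_1|/t .
$$
Thus the large factor $\varepsilon^{-2}$ multiplies no error term. In both cases $\nabla_y\psi=\sigma^{-2}\nabla U(x)-f$. By (6.7),
$$
\psi'=\langle\sigma^{-2}\nabla U(x)-f,w\rangle+O(E/t)+O_N(t^{N-3-2\kappa}). \tag{6.10}
$$
Finally, (6.8) gives $(|y|^2/t^2)'\le CE/t+O_N(t^{N-2})$.

*Step 4: integration.* The leading terms of (6.9) and (6.10) cancel. Hence
$$
E'\le\frac{C_2}{t}E+O_N(t^{N-3-2\kappa}),
$$
where $C_2\ge1$ does not depend on $N$, $t_0$ or $\varepsilon$.

Now fix $N>C_2+2\kappa+3$, large enough for Theorem 5.1. Then fix $\delta$ so small that the last term is at most $t^{C_2}$ and $\delta^{C_2+1}\le1/(8\Lambda^2)$. Since $E(t_0)=2\iota$, integration gives
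$$
E(t)\le2\iota\,(t/t_0)^{C_2}+t^{C_2+1}. \tag{6.11}
$$
In Case II the first term is zero. In Case I, for fixed $t_0$, it is at most $1/(8\Lambda^2)$ on $[t_0,\delta]$ once $\varepsilon$ is small.

Thus $E\le1/(4\Lambda^2)$, and (6.6) makes both inequalities in (6.5) strict. The solution therefore continues to $t=\delta$, and
$$
|x(\delta)|\ge|z(\delta)|-\delta/\Lambda\ge\delta/2 .
$$
In Case I this proves (i), with $x_0=z(t_0)$, $v_0=\hat z(t_0)/t_0$ and $t_0$ arbitrarily small.

In Case II, (6.11) gives $|x-z|\le t^2$ and $|x'|\le C$, uniformly in $t_0$. Let $t_0\to0$ along a sequence for which $(x(\delta),x'(\delta))$ converges. By continuous dependence, we obtain a solution of (6.2) on $(0,\delta]$ with the same bounds. It satisfies $x=te+o(t)$ and $\sigma x'\to0$ as $t\to0$. Since $\kappa\ge1$, the physical time $T=-\int_t^\delta ds/\sigma(s)$ tends to $-\infty$. This proves (ii). ∎

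**Corollary 6.4.** *Under Assumption 1.1, the equilibrium $0$ is Lyapunov stable if and only if it is a strict local minimum of $U$. In particular, this holds for every analytic potential in every dimension.*

*Proof.* Sufficiency is the Lagrange–Dirichlet theorem. If $0$ is not a strict local minimum, Theorem 6.3 gives motions that start arbitrarily close to $(0,0)$ and leave a fixed ball. ∎

## 7 Conclusions

For analytic potentials, and for subanalytic potentials of class $C^2$, stability of an equilibrium is equivalent to strict local minimality. It is therefore independent of the smooth kinetic energy. The proof constructs a formal motion by proximal steps and uses threshold identification to pass every finite accumulation of exponents. The growth constant in the energy estimate does not depend on the order of approximation, so a sufficiently accurate arc is followed by true motions. Systems with gyroscopic forces are not covered.

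## Appendix A. Proof of the Selection Theorem

We prove Proposition 2.5 following [2, 20]. Rescale so that $\ell=1$. We show by induction on $k$ that subsets of $2^{k+1}$ points suffice when $\dim F(x)\le k$ for all $x$. The case $k=0$ is immediate.

Let $P_x$ be the orthogonal projection onto the direction space of $F(x)$. For $x,x'\in Y$, choose $c\in F(x)$ nearest to $F(x')$. For $v\in F(x)$,
$$
\operatorname{dist}(v,F(x'))^2=\operatorname{dist}(c,F(x'))^2+\sum_i s_i^2\langle v-c,e_i\rangle^2. \tag{A.1}
$$
Here the $s_i\in(0,1]$ are the nonzero singular values of $(I-P_{x'})P_x$, and the $e_i$ are corresponding orthonormal right singular vectors. The first term is at most $d(x,x')^2$.

For each triple $\xi=(x,x',i)$, put
$$
H(\xi)=\{v\in F(x):\langle v-c,e_i\rangle=0\},\qquad r_\xi=d(x,x')/s_i .
$$
Give distinct triples $\xi$ and $\zeta=(y,y',j)$ the distance $d(x,y)+r_\xi+r_\zeta$.

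Any $2^k$ triples involve at most $2^{k+1}$ points. Take a $1$-Lipschitz selection of $F$ on these points. By (A.1), its value at $x$ lies within $r_\xi$ of $H(\xi)$. Projecting onto the spaces $H(\xi)$ gives a $1$-Lipschitz selection on the triples. Since $\dim H(\xi)\le k-1$, induction provides a subanalytic $C_0$-Lipschitz selection $g$ of $H$.

Define $h$ coordinatewise by
$$
h_l(x)=\inf_{\zeta=(y,y',j)}\big\{g_l(\zeta)+C_0r_\zeta+C_0d(x,y)\big\},
$$
and put $h=0$ if there are no triples. Then $h$ is $C$-Lipschitz, and $|h(x)-g(\xi)|\le Cr_\xi$ for every $\xi=(x,x',i)$.

Let $\phi(x)$ be the projection of $h(x)$ onto $F(x)$, and put $n_x=h(x)-\phi(x)$. Since $g(\xi)\in F(x)$, both $|\phi(x)-g(\xi)|$ and $|n_x|$ are at most $Cr_\xi$. Writing $d=d(x,x')$, we obtain
$$
\operatorname{dist}(\phi(x),F(x'))\le Cd,\qquad \|(I-P_{x'})P_x\|\,|n_x|\le Cd .
$$
The first bound implies $|n_{x'}|\le|n_x|+Cd$. With $x$ and $x'$ exchanged, it also gives
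$$
|(I-P_x)(\phi(x)-\phi(x'))|\le Cd .
$$
Finally,
$$
P_x(\phi(x)-\phi(x'))=P_x(h(x)-h(x'))+P_x(I-P_{x'})n_{x'},
$$
and the preceding bounds show that this has norm at most $Cd$. Thus $\phi$ is a Lipschitz selection of $F$. By definable choice, every step can be made subanalytic. ∎
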